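\documentclass{amsproc}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dimlc}{\dim_{loc}}
\newcommand{\dimulc}{\overline{\dim}_{loc}\,}
\newcommand{\dimllc}{\underline{\dim}_{loc}\,}
\DeclareMathOperator{\card}{card}

\begin{document}
\title[Random measures without separation]{Local dimensions of random homogeneous self-similar measures: exact overlaps and the $L^q$-spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

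\begin{abstract}
We determine the almost sure $L^q$-spectrum, for $q>1$, of a random homogeneous self-similar measure on the line when each of the underlying iterated function systems has a single contraction factor. These factors are arbitrary and may differ from one system to another. No separation or Diophantine condition is assumed. It follows that the multifractal formula of Hare, Hare and Troscheit holds on the whole increasing part of the spectrum as soon as there are no exact overlaps and the similarity dimension is at most one. For a completely general random homogeneous system on the line we compute the dimension of the measure and, in the absence of exact overlaps, obtain the multifractal formula for $0\le q\le 1$ wherever its value is at most one.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the multifractal analysis of random homogeneous self-similar measures on the line when no separation condition is imposed. Such a measure is built from finitely many weighted iterated function systems (IFS). At each level of the construction one IFS is drawn, independently of the other levels, and is applied to all the cylinders of that level.

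Hare, Hare and Troscheit \cite{HHT} showed that, under the uniform strong separation condition, the multifractal spectrum is almost surely the Legendre transform of an explicit function $\beta$. For overlapping systems of finite type with one common contraction factor, they expressed the local dimensions of regular measures through products of transition matrices. Both hypotheses prevent distinct cylinders from lying very close together, and most overlapping systems satisfy neither.

For a single IFS on the line, the guiding principle is that the formulas of the separated case can fail for only two reasons: two compositions of the maps coincide, which is called an exact overlap, or the predicted dimension exceeds one. Under exponential separation, this was proved by Hochman \cite{Ho} for the dimension of the measure, by Shmerkin \cite{Sh} for the $L^q$-spectrum, and by Jordan and Rapaport \cite{JR} for projections of ergodic measures. Barral and Feng \cite{BF} worked out the multifractal consequences. Exponential separation can fail when there are no exact overlaps \cite{Ba,BK}. It was recently removed from Hochman's theorem by Kittle and Kogler \cite{KK} and, independently, in \cite{OA}, which settled the exact overlaps conjecture. That theorem gives the local dimension at typical points. Multifractal analysis is about the remaining points, and requires the $L^q$-spectrum.

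Less is known in the random case. The $L^q$-spectra of random homogeneous measures were studied in \cite{GSSY}, and a random version of Hochman's theorem, again under exponential separation, is in \cite{SSS}. The theorem of \cite{Sh} allows the IFS to vary with the level, but the driving system must be uniquely ergodic, which excludes independent choices. The Markov-driven framework of Shmerkin and Usuki \cite{SU} includes random constructions and gives lower bounds for a worst case spectrum under Diophantine and transversality hypotheses.

Our aim is to establish the principle for the almost sure $L^q$-spectrum. We suppose that each IFS has a single contraction factor. The factors of the different IFS, and all the translations, are arbitrary real numbers. In Section \ref{sec:3} we prove that, almost surely,
\[
\tau_\omega(q)=(q-1)\min\{1,h_q/\chi\}\qquad\text{for all }q>1,
\]
where $\chi$ is the Lyapunov exponent and $h_q$ is the R\'enyi entropy rate of the random compositions (Theorem \ref{thm:main}). Exact overlaps are allowed, and they enter only through $h_q$.

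A variational principle reduces this to an entropy formula for ergodic measures on codings (Theorem \ref{thm:entropy}). If the formula fails, a long block of the coding has entropy hidden at scales much finer than its own. A counting idea from \cite{KK,OA} shows that this entropy is substantial at linearly many scales. Two further difficulties have to be overcome. First, the blocks of an ergodic process are dependent, so one block may cancel the contribution of another. Lemma \ref{lem:decouple} bounds this effect with no loss depending on how fine the hidden scales are. Second, the hidden scales of a block depend on which IFS were drawn, so many blocks could hide their entropy at the same few scales. A second moment estimate shows that independent choices rule this out.

Section \ref{sec:4} contains the multifractal analysis. If there are no exact overlaps and the similarity dimension is at most one, then the formula of \cite{HHT} holds almost surely, simultaneously at all exponents in the increasing part of the spectrum (Theorem \ref{thm:mf}). In Section \ref{sec:5} we allow unequal contraction factors within each IFS, and obtain the dimension of the measure and the part of the spectrum with $0\le q\le1$ (Theorem \ref{thm:general}). Examples are given in Section \ref{sec:6}. We do not settle the decreasing part of the spectrum, nor the range $q>1$ when one IFS has several contraction factors.

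\section{Notation and Definitions}\label{sec:2}

\subsection{Random iterated function systems}

We largely follow the notation of \cite{HHT}. Let $\A=\{1,\dots,m\}$ and $\Omega=\A^{\N}$, and let $\Prob$ be the Bernoulli measure on $\Omega$ with weights $\theta_j>0$. For each $j\in\A$ we are given a non-empty finite family $\fS_j$ of maps
\[
S_{j,k}(x)=r_{j,k}x+d_{j,k},\qquad 0<|r_{j,k}|<1,\qquad k\in\mathcal I_j,
\]
and probabilities $p_{j,k}>0$ with $\sum_kp_{j,k}=1$. These data form a \emph{random iterated function system} (RIFS). Put $\Lambda_{\omega,n}=\mathcal I_{\omega_1}\times\dots\times\mathcal I_{\omega_n}$, and for $\sigma\in\Lambda_{\omega,n}$ put
\[
S_{\omega,\sigma}=S_{\omega_1,\sigma_1}\circ\dots\circ S_{\omega_n,\sigma_n},\qquad
p_{\omega,\sigma}=\prod_{i=1}^n p_{\omega_i,\sigma_i},\qquad
r_{\omega,\sigma}=\prod_{i=1}^n r_{\omega_i,\sigma_i}.
\]
We write $\sigma^n$ and $\omega^n$ for the first $n$ letters of a sequence, and $\pi$ for the shift. The \emph{random self-similar measure} $\mu_\omega$ is the law of $\lim_nS_{\omega,\sigma^n}(0)$ when the $\sigma_i$ are independent with laws $(p_{\omega_i,k})_k$. Its support is the random attractor $K_\omega$. For a similarity $S$, let
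\[
m_{\omega,n}(S)=\sum\{p_{\omega,\sigma}:\sigma\in\Lambda_{\omega,n},\ S_{\omega,\sigma}=S\}.
\]

\begin{definition}
The RIFS has \textbf{no exact overlaps} if $\sigma\mapsto S_{\omega,\sigma}$ is injective on $\Lambda_{\omega,n}$ for all $\omega$ and $n$. It is \textbf{levelwise equicontractive} if $r_{j,k}=r_j$ does not depend on $k$.
\end{definition}

The first condition compares only codings over the same $\omega$, so the IFS $\bigcup_j\fS_j$ may well have exact overlaps. The \emph{Lyapunov exponent} is
\[
\chi=-\sum_{j,k}\theta_jp_{j,k}\log|r_{j,k}|.
\]
Logarithms are to base $2$. Constants in $O(\cdot)$ depend only on the RIFS and on any subscripts shown.

\subsection{Local dimensions and the $L^q$-spectrum}

The lower and upper local dimensions $\dimllc\mu(x)$ and $\dimulc\mu(x)$ are the lower and upper limits of $\log\mu(B(x,\delta))/\log\delta$ as $\delta\to0$. Their common value, if there is one, is $\dimlc\mu(x)$. The sets of $x\in K_\omega$ where the local, lower local and upper local dimension of $\mu_\omega$ equals $\alpha$ are denoted $E_{\omega,\alpha}$, $\underline{E}_{\omega,\alpha}$ and $\overline{E}_{\omega,\alpha}$. For $q\geq0$, the \emph{$L^q$-spectrum} is
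\[
\tau_\omega(q)=\liminf_{\delta\to0}\frac{\log\sum_J\mu_\omega(J)^q}{\log\delta},
\]
where $J$ runs over the intervals $[i\delta,(i+1)\delta)$ of positive measure. We use three standard facts; see \cite{Fa,FLR,LN}.
\begin{itemize}
\item[(D1)] For $q\ge0$, the set $\{x\in K_\omega:\dimllc\mu_\omega(x)\le\alpha\}$ has Hausdorff dimension at most $q\alpha-\tau_\omega(q)$, and is empty if this number is negative.
\item[(D2)] For $q>1$, we have $\dimllc\mu_\omega(x)\ge\tau_\omega(q)/(q-1)$ for $\mu_\omega$-a.a.\ $x$.
\item[(D3)] A finite measure $\mu$ satisfies $\dimllc\mu\ge s$ almost everywhere if and only if it vanishes on all Borel sets of Hausdorff dimension less than $s$.
\end{itemize}

\subsection{Entropy between two scales}

In this subsection all measures are finitely supported probability measures on $\R$, and a random variable is identified with its law. We write $H$ for Shannon entropy and $D(\cdot\|\cdot)$ for relative entropy. As in \cite{Va}, for $t\in\R$ and $\ell\in\N$ we set
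\[
H(Z;t)=\int_0^1H(\lfloor2^tZ+z\rfloor)\,dz,\qquad H(Z;t,\ell)=H(Z;t+\ell)-H(Z;t).
\]
Then
\begin{equation}\label{eq:cond}
H(Z;t,\ell)=\int_0^1H\bigl(\lfloor2^\ell(2^tZ+z)\rfloor\bigm|\lfloor2^tZ+z\rfloor\bigr)\,dz .
\end{equation}
These quantities are invariant under translation and reflection, and have the following properties.
\begin{itemize}
\item[(H1)] $H(Z;t)=H(\lfloor2^tZ\rfloor)+O(1)$. Moving $Z$ by $O(2^{-t})$ changes $H(Z;t)$ by $O(1)$, and $|H(Z;t)-H(Z;t')|\le|t-t'|+O(1)$. Also $H(Z;t)\le H(Z)$, with equality for large $t$.
\item[(H2)] $H(\nu;t,\ell)$ lies in $[0,\ell]$ and is concave in $\nu$. Hence $H(\nu*\zeta;t,\ell)\ge H(\nu;t,\ell)$.
\item[(H3)] If $\delta=\E\min\{1,2^{t+\ell}|Z-Z'|\}$, then $|H(Z;t,\ell)-H(Z';t,\ell)|\le(\ell+2)\sqrt\delta$.
\item[(H4)] $H(\nu*\zeta^{*k};t)-H(\nu;t)\le k\bigl(H(\nu*\zeta;t)-H(\nu;t)\bigr)+O_k(1)$.
\end{itemize}
Property (H1) is elementary and (H2) follows from \eqref{eq:cond}. Property (H4) is the Kaimanovich--Vershik inequality \cite{KV} after rounding to $2^{-t}\Z$; see \cite[Section 4]{Ho}.

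For (H3), let $\delta_z$ be the probability that $Z$ and $Z'$ lie in different cells of the finer partition in \eqref{eq:cond}, so that $\int_0^1\delta_z\,dz=\delta$. The laws of the two cells have a common part of mass $1-\delta_z$. The conditional entropy of a mixture of two laws exceeds the average of their conditional entropies by an amount between $0$ and the entropy of the mixing weights. So the two integrands differ by at most $\ell\delta_z+H(\delta_z,1-\delta_z)$. Now use $H(x,1-x)\le2\sqrt x$ and integrate.

\section{The $L^q$-Spectrum without Separation}\label{sec:3}

\subsection{The spectrum and the entropy formula}

Throughout this section the RIFS is levelwise equicontractive. For $q>1$ the sums $\sum_Sm_{\omega,n}(S)^q$ form a supermultiplicative cocycle. By Kingman's theorem the limit
\[
h_q=\lim_{n\to\infty}\frac{-1}{(q-1)n}\log\sum_Sm_{\omega,n}(S)^q
\]
exists almost surely and in mean, and is constant. Our main result is the following.

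\begin{theorem}\label{thm:main}
For every levelwise equicontractive RIFS on $\R$ and $\Prob$-a.a.\ $\omega$,
\[
\tau_\omega(q)=(q-1)\min\{1,h_q/\chi\}\qquad\text{for all }q>1,
\]
and the lower limit defining $\tau_\omega(q)$ is a limit. In particular, if there are no exact overlaps, then
\[
\tau_\omega(q)=\min\Bigl\{q-1,\ \frac{\sum_j\theta_j\log\sum_kp_{j,k}^q}{\sum_j\theta_j\log|r_j|}\Bigr\}.
\]
\end{theorem}

It will be deduced from a statement about invariant measures. Let $\B=\{(j,k):j\in\A,\ k\in\mathcal I_j\}$, and let $\mathcal M$ be the set of shift-invariant probability measures on $\B^\N$ whose projection to $\Omega$ is $\Prob$. For $(\omega,\sigma)\in\B^\N$ put
\[
s_n=-\sum_{i=1}^n\log|r_{\omega_i}|,\qquad T_n=S_{\omega,\sigma^n}(0),\qquad\xi_n=\lfloor2^{s_n}T_n\rfloor.
\]
We also write $s(w)$ for the value of $s_n$ when $\omega^n=w$. The increments of $s_n$ are bounded above and away from zero, $T_n=O(1)$, and
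\begin{equation}\label{eq:split}
T_{n+n'}=T_n+r_{\omega_1}\cdots r_{\omega_n}\,T_{n'}\circ\pi^n.
\end{equation}
For $\Q\in\mathcal M$ consider the conditional entropies
\[
H_n=H(\sigma^n\mid\omega^n),\qquad F_n=H(\sigma^n\mid\omega^n,\xi_n),\qquad G_n=H(T_n\mid\omega^n).
\]
The sequences $H_n$ and $G_n$ are subadditive. By \eqref{eq:split}, the pair $(\omega^{n+n'},\xi_{n+n'})$ leaves $O(1)$ possibilities for $\xi_n$, and together with $\sigma^n$ it leaves $O(1)$ possibilities for $\xi_{n'}\circ\pi^n$. Thus
\begin{equation}\label{eq:Fsub}
F_{n+n'}\le F_n+F_{n'}+C_0
\end{equation}
for a constant $C_0$ depending only on the RIFS. Let $h$, $f$ and $g$ be the limits of $H_n/n$, $F_n/n$ and $G_n/n$, and define $\gamma$ by
\[
\gamma\chi=h-f=\lim_{n\to\infty}\tfrac1nH(\xi_n\mid\omega^n).
\]
Clearly $\gamma\le\min\{1,g/\chi\}$.

\begin{theorem}\label{thm:entropy}
If $\Q\in\mathcal M$ is ergodic, then $\gamma=\min\{1,g/\chi\}$.
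\end{theorem}

We first prove three lemmas on finitely supported measures and two on ergodic measures. The proofs of the two theorems close the section.

\subsection{Branching, growth and decoupling}

For $s\in\R$, let $b(\nu,s)$ be the largest possible value of $\sum_i\kappa_i$, where $\kappa_i\ge0$ and
\[
\nu\ge\sum_i\kappa_i\,\tfrac12(\delta_{x_i}+\delta_{y_i}),\qquad2^{-s-1}<|x_i-y_i|\le2^{-s}.
\]
Note that $b(\nu*\zeta,s)\ge b(\nu,s)$ and $b(\nu^{*k},s)\ge1-(1-b(\nu,s))^k$.

The first lemma rests on the observation, used in \cite{KK,OA}, that a sum of $k$ copies of a block of length $n$ has entropy $O(n\log k)$.

\begin{lemma}\label{lem:branch}
For $c>0$ and $M\in\N$ there is $\kappa\in(0,1)$ with the following property. Suppose $\nu$ is supported on a sum of $n$ sets, each with at most $M$ elements. If $t\in\Z$ and $H(\nu)-H(\nu;t)\ge cn$, then $b(\nu,u)\ge\kappa$ for at least $\kappa n$ integers $u\ge t$.
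\end{lemma}

\begin{proof}
Let $0<x\le1$ and $k=\lceil1/x\rceil$. If $b(\nu,u)\ge x$, then $b(\nu^{*k},u)\ge1/2$. The uniform measure on two points at distance $d\in(2^{-u-1},2^{-u}]$ has $H(\,\cdot\,;u-1,1)=2^{u-1}d>1/4$. So $H(\nu^{*k};u-1,1)\ge1/8$ by (H2). Since $\nu^{*k}$ has at most $(k+1)^{Mn}$ atoms, summing over $u$ gives
\begin{equation}\label{eq:count}
\card\{u\in\Z:b(\nu,u)\ge x\}\le8Mn\log(2+1/x).
\end{equation}

Write $e(u)=H(\nu;u,1)$. Let $0<\eta\le1$ and $a=\lceil3+2\log(1/\eta)\rceil$. We claim that
\begin{equation}\label{eq:pair}
e(u)\ge\eta\quad\Longrightarrow\quad b(\nu,u')\ge\eta^2/(4a)\ \text{ for some integer }u'\in[u,u+a).
\end{equation}
Fix the translation $z$ in \eqref{eq:cond}. In each cell of length $2^{-u}$, match all the mass of the lighter half with an equal mass from the heavier half. Let $m_z$ be the total mass used, counting both halves. By Jensen's inequality the integrand in \eqref{eq:cond} is at most $\sqrt{2m_z}$, so $\int_0^1m_z\,dz\ge\eta^2/2$. Matched points at distance at most $2^{-u-a}$ lie within $2^{-u-a}$ of the midpoint of a cell. On average over $z$, such points carry mass at most $2^{1-a}\le\eta^2/4$. The other pairs fall into $a$ dyadic classes of distances, and averaging the matchings over $z$ gives \eqref{eq:pair}.

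By \eqref{eq:count} and \eqref{eq:pair}, we have $e(u)\ge\eta$ for at most $O(Mn\log^2(2/\eta))$ integers $u$. Applying this to $\eta/2,\eta/4,\dots$ yields
\[
\sum_{u:\,e(u)<\eta}e(u)=O\bigl(Mn\,\eta\log^2(2/\eta)\bigr).
\]
Choose $\eta=\eta(c,M)$ so that this is at most $cn/2$. As $\sum_{u\ge t}e(u)\ge cn$ and $e(u)\le1$, at least $cn/2$ integers $u\ge t$ have $e(u)\ge\eta$. By \eqref{eq:pair} we may take $\kappa=\min\{\eta^2/(4a),c/(2a)\}$.
\end{proof}

The next lemma is an elementary substitute for the inverse theorem of \cite{Ho}, and uses (H4) in the same way.

\begin{lemma}\label{lem:growth}
For $\kappa>0$ and $\ell\in\N$ there is $k\in\N$ with the following property. Let $L$ be a multiple of $\ell$, and let the supports of $\nu$ and $\zeta$ have diameter at most $L2^{-t}$. Let $V\subseteq\{\ell,2\ell,\dots,L\}$, and suppose that for each $y\in V$ we have $b(\zeta,s)\ge\kappa$ for some $s\in[t+y,t+y+1]$. Then
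\[
H(\nu*\zeta;t,L)\ge H(\nu;t,L)+\frac1k\sum_{y\in V}\bigl(\ell-6-H(\nu;t+y-\ell,\ell)\bigr)-O_k(\log2L).
\]
\end{lemma}

\begin{proof}
Fix $y\in V$. Let $W$ be a sum of $4^\ell$ independent variables, each uniform on two points at a distance in $(2^{-t-y-2},2^{-t-y}]$. By the Erd\H{o}s--Littlewood--Offord inequality \cite{Er}, any interval of length $2^{-t-y-2}$ contains $W$ with probability at most $2^{-\ell}$. Thus $H(W;t+y)\ge\ell-2$. The variance of $2^{t+y-\ell}W$ is at most $1/4$, and an integer-valued variable of variance at most $1$ has entropy less than $3$. Thus $H(W;t+y-\ell)\le3$, and $H(W;t+y-\ell,\ell)\ge\ell-5$.

Choose $k$ so that $k$ trials with success probability $\kappa$ give at least $4^\ell$ successes with probability at least $1-1/\ell$. Expanding $\zeta^{*k}$ and using (H2), we get $H(\zeta^{*k};t+y-\ell,\ell)\ge\ell-6$. Now split $[t,t+L]$ into intervals of length $\ell$ and apply (H2) on each:
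\[
H(\nu*\zeta^{*k};t,L)\ge H(\nu;t,L)+\sum_{y\in V}\bigl(\ell-6-H(\nu;t+y-\ell,\ell)\bigr).
\]
The result follows from (H4) at $t+L$, since $H(\,\cdot\,;t)=O_k(\log2L)$ for all the measures involved.
\end{proof}

We now compare a sum of dependent variables with a convolution. Let $Z_1,\dots,Z_I$ be real random variables, and let $\nu_1,\dots,\nu_I$ be finitely supported probability measures with $\nu_i(\{Z_i\})>0$ almost surely. Put
\[
\Delta=D\bigl(\text{law of }(Z_1,\dots,Z_I)\,\big\|\,\nu_1\times\dots\times\nu_I\bigr),\qquad
X=-\sum_i\E\log\nu_i(\{Z_i\}).
\]
For each $i$ and each integer $t\ge0$, let $\mathcal D_{i,t}$ be a partition of $\R$ into intervals of length at most $2^{-t}$, each of which is the union of two intervals of $\mathcal D_{i,t+1}$. Let $\mathcal C_t$ be the tuple whose $i$'th entry is the interval of $\mathcal D_{i,t}$ containing $Z_i$. Let $\nu_{i,t}$ be $\nu_i$ conditioned on that interval.

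\begin{lemma}\label{lem:decouple}
For each $t$, let $\mathcal J_t$ be a set of at most $L+1$ indices which is determined by $\mathcal C_t$. Then, for every $N$,
\[
\sum_{t=0}^{N-1}H\Bigl(\sum_iZ_i;t,L\Bigr)\ge\sum_{t=0}^{N-1}\E\,H\Bigl(\mathop{\ast}_{i\in\mathcal J_t}\nu_{i,t};t,L\Bigr)-3N-X-C_L\Delta,
\]
where $C_L$ depends only on $L$.
\end{lemma}

\begin{proof}
We begin by rounding the summands in such a way that the errors do not accumulate. Start from an interval of $\mathcal D_{i,t}$ of positive $\nu_i$-measure and pass repeatedly to the heavier of its two subintervals, taking the left one in case of a tie. This selects an atom of $\nu_i$. Let $\phi_{i,t}$ map the interval to that atom.

Given an atom $x$, call $u\ge0$ a \emph{turn} if $x$ lies in the rejected subinterval of its $\mathcal D_{i,u}$-interval. The mass at least halves at each turn, so there are at most $-\log\nu_i(\{x\})$ turns. If $\phi_{i,t}(x)\ne x$, then $|x-\phi_{i,t}(x)|\le2^{-u}$, where $u$ is the first turn with $u\ge t$. Therefore
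\begin{equation}\label{eq:round}
\sum_{t\ge0}2^t\sum_i\E|Z_i-\phi_{i,t}(Z_i)|\le2X.
\end{equation}

Fix an integer $a=a(L)$ with $2^{a-L}\ge(L+2)^3$, and let $Y_t=\sum_i\phi_{i,t+a}(Z_i)$. By (H3), \eqref{eq:round} and the inequality $(L+2)\sqrt\delta\le1+(L+2)^2\delta$,
\[
\sum_{t<N}H\Bigl(\sum_iZ_i;t,L\Bigr)\ge\sum_{t<N}H(Y_t;t,L)-N-X.
\]
By (H2), $H(Y_t;t,L)$ is at least the expectation of the same quantity for the law of $Y_t$ given $\mathcal C_t$.

Let $\Delta_t$ be the relative entropy of the law of $\mathcal C_{t+a}$ given $\mathcal C_t$, with respect to its law under $\prod_i\nu_{i,t}$. By the chain rule $\E\Delta_t=d_{t+a}-d_t$, where $d_t\in[0,\Delta]$ is the relative entropy of the law of $\mathcal C_t$ with respect to its law under $\prod_i\nu_i$. Hence $\sum_t\E\Delta_t\le a\Delta$.

The variable $Y_t$ is a function of $\mathcal C_{t+a}$. By Pinsker's inequality, its law given $\mathcal C_t$ is within total variation $\sqrt{\Delta_t}$ of the convolution of all the image measures $\phi_{i,t+a}\nu_{i,t}$. By (H3), replacing it by this convolution costs at most
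\[
(L+2)\Delta_t^{1/4}\le1+(L+2)^4\Delta_t.
\]
By (H2) we may then discard the factors with $i\notin\mathcal J_t$. Undoing the rounding in the remaining factors moves the sum by at most $(L+1)2^{-t-a}$, which costs at most $1$ by (H3). This proves the lemma with $C_L=a(L+2)^4$.
\end{proof}

\subsection{Components of ergodic measures}

Fix an ergodic $\Q\in\mathcal M$, and let $\mathsf K_n=-\log\Q(\xi_n\mid\omega^n)$ be the conditional information of $\xi_n$.

\begin{lemma}\label{lem:smb}
We have $\mathsf K_n/n\to\gamma\chi$ in $L^1(\Q)$.
\end{lemma}

\begin{proof}
Write $\mathsf K_n=\mathsf I_n-\mathsf J_n$, where $\mathsf I_n=-\log\Q(\sigma^n\mid\omega^n)$ and $\mathsf J_n=-\log\Q(\sigma^n\mid\omega^n,\xi_n)$. The Shannon--McMillan theorem for $\Q$ and $\Prob$ gives $\mathsf I_n/n\to h$ in $L^1$. Since $0\le\mathsf J_n\le\mathsf I_n$ and $\E\mathsf J_n/n\to f$, it suffices to show that $(\mathsf J_n/n-f)_+\to0$ in probability.

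Fix $e\in\N$ and $0\le a<e$. Cut $\{1,\dots,n\}$ into an initial piece of length $a$, blocks of length $e$, and a final piece of length less than $e$. Knowing $\omega^n$ and $\xi_n$, guess $\sigma^n$ from left to right as follows. On the two end pieces, guess uniformly. For the block following position $j$, first guess $\xi_e\circ\pi^j$ uniformly among the $O(1)$ values compatible with $\xi_n$ and the earlier letters. Then guess the block according to $\Q(\sigma^e\in\cdot\mid\omega^e,\xi_e)$, giving up if this is undefined.

If $2^{-A}$ is the probability of guessing the true coding, then
\[
A\le\sum_{j<n,\ j\equiv a\bmod e}\mathsf J_e\circ\pi^j+O(e+n/e),\qquad\E\,2^{\mathsf J_n-A}\le1.
\]
By Markov's inequality, outside a set of probability $e2^{-\varepsilon n}$ we have $\mathsf J_n\le A+\varepsilon n$ for every $a$. Average over $a$ and apply Birkhoff's theorem. With probability tending to one, $\mathsf J_n/n\le F_e/e+O(1/e)+2\varepsilon$. Now let $e\to\infty$ and $\varepsilon\to0$.
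\end{proof}

For $w\in\A^n$, let $\nu_w$ be the law of $T_n$ given $\omega^n=w$. Let $z$ be uniform on $[0,1)$ and independent of $(\omega,\sigma)$. For $v\in\Z$, the \emph{cells of level $v$} are the intervals $2^{-v}[i,i+1)-z$, $i\in\Z$. The \emph{component} $\nu^{[v]}$ is the random measure obtained by conditioning $\nu_{\omega^n}$ on the cell of level $v$ that contains $T_n$.

\begin{lemma}\label{lem:uniform}
There are positive numbers $\varepsilon_\ell\to0$ such that, for all integers $\ell\ge1$ and $y\ge0$,
\[
\limsup_{n\to\infty}\frac1n\,\E\sum_{0\le v\le s_n}\bigl|H(\nu^{[v]};v+y,\ell)-\gamma\ell\bigr|\le\varepsilon_\ell\,\ell.
\]
\end{lemma}

\begin{proof}
Given $\omega^n=w$, the mean of $\nu^{[v]}$ is $\nu_w$. By (H2), telescoping and (H1),
\[
\E\sum_{0\le v\le s_n}H(\nu^{[v]};v+y,\ell)\le\ell\,H(\xi_n\mid\omega^n)+O_{y,\ell}(1)=\gamma\ell\,\E s_n+o(n).
\]
So it suffices to bound the sum of the terms $(\gamma\ell-H(\nu^{[v]};v+y,\ell))_+$. We may assume that $e=\lfloor\ell/\chi\rfloor\ge1$.

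Condition on $\omega^n=w$, and let $j=j(v)$ be the least index with $s_j\ge v+y$. We discard the $O_{y,\ell}(1)$ values of $v$ for which there is no such $j\le n-e$. Let $\mathcal G$ be generated by $z$, the cell of level $v$ containing $T_n$, and $\sigma^j$. Let $\rho$ be the law of $(\sigma_{j+1},\dots,\sigma_{j+e})$ given $\mathcal G$. Let $\rho_0$ be the law of $\sigma^e$ given only that $\omega^e=(w_{j+1},\dots,w_{j+e})$.

The entropy of $\xi_e\circ\pi^j$ under $\rho$ is at least $\E[\mathsf K_e\circ\pi^j\mid\mathcal G]-D(\rho\|\rho_0)$. By \eqref{eq:split} and (H1), the law of $T_n$ given $\mathcal G$ therefore satisfies
\[
H(\,\cdot\,;v+y,\ell)\ge\E[\mathsf K_e\circ\pi^j\mid\mathcal G]-D(\rho\|\rho_0)-|s_e\circ\pi^j-\ell|-O(1).
\]
The component $\nu^{[v]}$ is an average of these laws. By (H2), still conditionally on $w$,
\begin{multline*}
\E\bigl(\gamma\ell-H(\nu^{[v]};v+y,\ell)\bigr)_+\\
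\le\E\bigl[\,|\mathsf K_e\circ\pi^j-\gamma\ell|+|s_e\circ\pi^j-\ell|+D(\rho\|\rho_0)\bigr]+O(1).
\end{multline*}
Given $z$ and $\sigma^j$, there are $O(1)$ possible cells of level $v$. So, at a cost of $O(1)$, we may replace $\rho$ by the law conditioned on $w$ and $\sigma^j$ alone. The bound then depends on $v$ only through $j$, and each $j$ arises from $O(1)$ values of $v$.

Sum over $0\le j\le n-e$ and average over $w$. The relative entropies contribute
\[
\sum_{j=0}^{n-e}\bigl(H_e-H(\sigma_{j+1},\dots,\sigma_{j+e}\mid\omega^n,\sigma^j)\bigr)\le nH_e-eH_n+O(e^2),
\]
and $H_n\ge nh$. Hence the upper limit in the lemma is
\[
O\bigl(\E|\mathsf K_e-\gamma\ell|+\E|s_e-\ell|+(H_e-eh)+1\bigr).
\]
This does not depend on $y$, and it is $o(\ell)$ by Lemma \ref{lem:smb} and the law of large numbers.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
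Suppose that $\gamma<1$ and $c=(g-\gamma\chi)/3>0$. Let $M=\max_j\card\mathcal I_j\ge2$, and take $\kappa$ from Lemma \ref{lem:branch}. We shall choose integers $\ell$, $L$, $n$ and $I$ in this order, each large in terms of the previous ones, with $L$ a multiple of $\ell$.

\emph{Step 1: Hidden scales.} For a word $w\in\A^{n'}$ with $n\le n'<2n$, the quantity
\[
H(\nu_w)-H(\nu_w;\lceil s(w)\rceil+L+1)
\]
lies in $[0,n'\log M]$ and has mean $3cn'+o(n')$. For large $n$ it is therefore at least $cn'$ with probability at least $c/\log M$. For each such $w$, Lemma \ref{lem:branch} provides a set $U(w)$ of exactly $\lceil\kappa n\rceil$ integers such that
\begin{equation}\label{eq:U}
u\ge s(w)+L+1\quad\text{and}\quad b(\nu_w,u)\ge\kappa\qquad\text{for all }u\in U(w).
\end{equation}
For the other words put $U(w)=\emptyset$. In all cases $\card U(w)\le n$.

\emph{Step 2: Blocks.} Let $n_0,\dots,n_{I-1}$ be uniform on $\{n,\dots,2n-1\}$, independent of each other and of $(\omega,\sigma,z)$. Put
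\begin{gather*}
j_i=n_0+\dots+n_{i-1},\qquad w_i=(\omega_{j_i+1},\dots,\omega_{j_{i+1}}),\qquad a_i=\lfloor s_{j_i}\rfloor,\qquad N=a_I,\\
R_i=r_{\omega_1}\cdots r_{\omega_{j_i}},\qquad Z_i=R_i\,T_{n_i}\circ\pi^{j_i}.
\end{gather*}
Thus $\sum_{i<I}Z_i=T_{j_I}$. Let $\nu_i^{[v]}$ be $\nu_{w_i}$ conditioned on the cell of level $v$ containing $T_{n_i}\circ\pi^{j_i}$. Given the lengths, stationarity shows that $w_i$ and these measures are jointly distributed as the word and the components in Lemma \ref{lem:uniform}, with $n_i$ in place of $n$.

\emph{Step 3: The hidden scales have positive density.} Fix an integer $1\le y\le L$. Say that block $i$ \emph{hits} $t\in\Z$ if $t+y-a_i\in U(w_i)$. In that case put
\[
W_{i,t}=b\bigl(\nu_i^{[t-a_i]},\,t+y-a_i\bigr),
\]
and otherwise put $W_{i,t}=0$. By \eqref{eq:U}, block $i$ hits only integers $t>a_{i+1}$. We claim that there are $\kappa_1,c_1>0$, independent of $y,\ell,L,n$ and $I$, such that for large $I$
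\begin{equation}\label{eq:hits}
\E\card\{0\le t<N:\max_iW_{i,t}\ge\kappa_1\}\ge c_1nI.
\end{equation}

For $u\in U(w_i)$, two points at distance at most $2^{-u}$ lie in the same cell of level $u-y$ for at least half of all $z$. Restricting the pairs in the definition of $b(\nu_{w_i},u)$ to these cells gives $\E[b(\nu_i^{[u-y]},u)\mid w_i]\ge\kappa/2$. Hence
\begin{equation}\label{eq:first}
\E\sum_{i,t}W_{i,t}\ge2\kappa_1nI,\qquad\text{where }\kappa_1=\frac{c\kappa^2}{4\log M}.
\end{equation}

Let $N_t$ be the number of blocks that hit $t$. Then $\sum_tN_t\le nI$, and
\[
\sum_tN_t^2=\sum_{i,i'}\card\bigl((a_i+U(w_i))\cap(a_{i'}+U(w_{i'}))\bigr).
\]
The pairs with $|i-i'|\le1$ contribute at most $3nI$. Let $\psi(x)$ be the probability that $x\in U(w_0)$, so that $\sum_x\psi(x)\le n$. Because $\Prob$ is a Bernoulli measure, for $i'>i$ the word $w_{i'}$ has the law of $w_0$ and is independent of $(a_i,w_i,a_{i'})$. So, for fixed $i$, the pairs with $i'\ge i+2$ contribute on average
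\[
\E\sum_{u\in U(w_i)}\ \sum_{i'\ge i+2}\psi(a_i+u-a_{i'}).
\]
Condition on $\omega$ and $n_0,\dots,n_i$. Any integer $j$ equals some $j_{i'}$ with $i'\ge i+2$ with probability at most $1/n$. Indeed, at most one block starts in $[j-2n+1,j-n]$, and that block must then have one particular length. Each integer equals $\lfloor s_j\rfloor$ for $O(1)$ values of $j$, so the inner sum has conditional mean at most
\[
\frac1n\sum_j\psi(a_i+u-\lfloor s_j\rfloor)=O(1).
\]
It follows that
\begin{equation}\label{eq:second}
\E\sum_tN_t^2=O(nI).
\end{equation}

Let $\Gamma=\{t:\max_iW_{i,t}\ge\kappa_1\}$. Since $W_{i,t}\le1$, we have $\sum_{i,t}W_{i,t}\le\kappa_1nI+\sum_{t\in\Gamma}N_t$. By \eqref{eq:first}, \eqref{eq:second} and the Cauchy--Schwarz inequality, $\E\card\Gamma\ge2c_1nI$ for a suitable $c_1$. For fixed $n$ and $L$ there are finitely many sets $U(w)$, so the number of $t\in\Gamma$ outside $[0,N)$ is bounded independently of $I$. This proves \eqref{eq:hits}.

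\emph{Step 4: Decoupling.} Condition on the lengths, on $z$ and on $\omega^{j_I}$. We apply Lemma \ref{lem:decouple} to $Z_0,\dots,Z_{I-1}$. For $\nu_i$ and $\mathcal D_{i,t}$ we take the images, under multiplication by $R_i$, of $\nu_{w_i}$ and of the cells of level $t-a_i$. Then $\nu_{i,t}$ is the image of $\nu_i^{[t-a_i]}$.

For $0\le t<N$, define $i(t)$ by $a_{i(t)}\le t<a_{i(t)+1}$. Let $V_t$ be the set of $y\in\{\ell,2\ell,\dots,L\}$ for which the numbers of Step 3 satisfy $\max_iW_{i,t}\ge\kappa_1$. For each $y\in V_t$ select the least maximizing index, which is necessarily different from $i(t)$. Let $\zeta_t$ be the convolution of the $\nu_{i,t}$ over the distinct selected indices, with $\zeta_t=\delta_0$ if there are none. Let $\mathcal J_t$ consist of the selected indices and $i(t)$.

We have $\E X=\E\sum_iG_{n_i}=O(nI)$. Relative entropy does not increase when we pass from the blocks of $\sigma$ to the $Z_i$, and $H_{j_I}\ge hj_I$. Hence
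\[
\E\Delta\le\E\Bigl(\sum_iH_{n_i}-H_{j_I}\Bigr)\le\E\sum_i(H_{n_i}-hn_i)\le nI/C_L
\]
once $n$ is large. On the other side of the lemma, telescoping and (H1) give
\[
\E\sum_{t<N}H(T_{j_I};t,L)\le\gamma L\,\E N+nI
\]
once $I$ is large, where $T_{j_I}$ carries its conditional law. Since $N=O(nI)$, we conclude that
\begin{equation}\label{eq:upper}
\E\sum_{t<N}H(\nu_{i(t),t}*\zeta_t;t,L)\le\gamma L\,\E N+O(nI).
\end{equation}
The implied constant does not depend on $\ell$ or $L$.

\emph{Step 5: Growth.} If $y\in V_t$ and $i$ is the selected index, then $b(\zeta_t,s)\ge\kappa_1$ for $s=t+y+s_{j_i}-a_i$. So Lemma \ref{lem:growth} applies to $\nu_{i(t),t}$, $\zeta_t$ and $V_t$, with some $k=k(\kappa_1,\ell)$.

For $i=i(t)$ and $v=t-a_i$, we have $0\le v\le s(w_i)$, and (H1) gives
\[
H(\nu_{i,t};t+y,\ell')=H(\nu_i^{[v]};v+y,\ell')+O(1)
\]
for all $y$ and $\ell'$. Apply Lemma \ref{lem:uniform} to each block. There are $\varepsilon'_{\ell'}=3\varepsilon_{\ell'}+O(1/\ell')$ such that, for large $n$, all $0\le y\le L$ and $\ell'\in\{\ell,L\}$,
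\[
\E\sum_{t<N}\bigl|H(\nu_{i(t),t};t+y,\ell')-\gamma\ell'\bigr|\le\varepsilon'_{\ell'}\,\ell'\,nI.
\]
Assume $(1-\gamma)\ell>6$. Sum Lemma \ref{lem:growth} over $t$, and use \eqref{eq:hits} for each of the $L/\ell$ values of $y$. The left side of \eqref{eq:upper} is then at least
\[
\gamma L\,\E N+nI\Bigl[\frac{L}{k\ell}\Bigl(c_1\bigl((1-\gamma)\ell-6\bigr)-\varepsilon'_\ell\ell\Bigr)-\varepsilon'_LL-O_k(\log2L)\Bigr].
\]
Choose $\ell$ so that $c_1((1-\gamma)\ell-6)-\varepsilon'_\ell\ell\ge c_1(1-\gamma)\ell/2$. This fixes $k$, and the square bracket then tends to infinity with $L$. Choose $L$ so that the bracket exceeds the implied constant in \eqref{eq:upper}. For large $n$, and then large $I$, we have a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $q>1$ and put
\[
\Sigma_n(\omega,q)=\sum_{x\in\Z}\Bigl(\sum_{\sigma\in\Lambda_{\omega,n}:\ \xi_n=x}p_{\omega,\sigma}\Bigr)^q.
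\]
The point coded by $\sigma$ is within $O(2^{-s_n})$ of $T_n$. So $\Sigma_n$ is comparable to the sum in the definition of $\tau_\omega(q)$ whenever $2^{-s_{n+1}}<\delta\le2^{-s_n}$.

For a probability measure $\rho$ on $\B^n$ and a function $Y$ on $\B^n$, two applications of Jensen's inequality give
\begin{multline}\label{eq:gibbs}
H(Y\mid\omega^n)+q\bigl(H(\sigma^n\mid\omega^n,Y)+\E\log p_{\omega,\sigma^n}\bigr)\\
\le\E\log\sum_x\Bigl(\sum_{\sigma\in\Lambda_{\omega,n}:\ Y=x}p_{\omega,\sigma}\Bigr)^q.
\end{multline}
For any given law of $\omega^n$, equality holds for suitable conditional laws of $\sigma^n$. When $Y=\xi_n$, the left side is
\[
\Phi_n(\rho)=H(\sigma^n\mid\omega^n)+(q-1)H(\sigma^n\mid\omega^n,\xi_n)+q\,\E\log p_{\omega,\sigma^n}.
\]
This is continuous and concave in $\rho$. If $\rho'$ and $\rho''$ are the marginals of $\rho$ on the first $n$ and the last $n'$ letters, the argument for \eqref{eq:Fsub} gives
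\begin{equation}\label{eq:Phisub}
\Phi_{n+n'}(\rho)\le\Phi_n(\rho')+\Phi_{n'}(\rho'')+C_0(q-1).
\end{equation}
Taking $\omega^{n+n'}$ deterministic, we see that $\log\Sigma_n+C_0(q-1)$ is a subadditive cocycle. By Kingman's theorem, almost surely,
\begin{equation}\label{eq:P}
\lim_n\frac1n\log\Sigma_n(\omega,q)=P(q):=\inf_n\frac{\E\log\Sigma_n(\cdot,q)+C_0(q-1)}{n}.
\end{equation}
Since $\log\Sigma_n$ is convex in $q$, this holds almost surely for all $q>1$ at once. As $s_n/n\to\chi$, we get $\tau_\omega(q)=-P(q)/\chi$, as a limit. It remains to prove that
\[
P(q)=(1-q)\min\{\chi,h_q\}.
\]
The inequality $\ge$ holds because $\xi_n$ takes $O(2^{s_n})$ values and $\Sigma_n\ge\sum_Sm_{\omega,n}(S)^q$.

For the converse we use Misiurewicz's argument for the variational principle. For $\Q\in\mathcal M$ let
\[
\Phi(\Q)=\inf_e\frac{\Phi_e(\Q)+C_0(q-1)}{e}=h+(q-1)f+q\,\E\log p_{\omega_1,\sigma_1}.
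\]
Choose $\rho_n$ on $\B^n$ such that $\omega^n$ has its $\Prob$-distribution and $\Phi_n(\rho_n)=\E\log\Sigma_n$. Let $\Q_n\in\mathcal M$ be the average of the first $n$ shifts of $\rho_n^{\N}$. Cut $\{1,\dots,n\}$ into blocks of length $e$ in the $e$ possible ways. By \eqref{eq:Phisub} and concavity,
\[
\Phi_e(\Q_n)+C_0(q-1)\ge\frac en\,\Phi_n(\rho_n)-O_q(e^2/n).
\]
So every limit point $\Q$ of $(\Q_n)$ has $\Phi(\Q)\ge P(q)$.

The function $\Phi$ is upper semicontinuous. It is also affine, since on mixtures of two measures $\Phi_e$ is affine up to an error of at most $q$. It therefore attains its maximum at an extreme point of $\mathcal M$. Such a point is ergodic, because $\Prob$ is ergodic. Thus we may take $\Q$ ergodic with $\Phi(\Q)\ge P(q)$.

By Theorem \ref{thm:entropy}, $h-f$ equals $\chi$ or $g$. In the first case
\[
\Phi(\Q)=(1-q)\chi+q\bigl(h+\E\log p_{\omega_1,\sigma_1}\bigr)\le(1-q)\chi.
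\]
In the second case, \eqref{eq:gibbs} with $Y=T_n$ gives
\[
\Phi(\Q)=g+q\bigl(h-g+\E\log p_{\omega_1,\sigma_1}\bigr)\le(1-q)h_q.
\]
This proves the formula. Finally, if there are no exact overlaps, then $\sum_Sm_{\omega,n}(S)^q=\prod_{i\le n}\sum_kp_{\omega_i,k}^q$, and the last assertion follows from the law of large numbers.
\end{proof}

\section{Multifractal Analysis without Separation}\label{sec:4}

For any RIFS, define $\beta(q)$ as in \cite{HHT} by
\[
\sum_j\theta_j\log D_j(q)=0,\qquad\text{where }D_j(q)=\sum_kp_{j,k}^q|r_{j,k}|^{\beta(q)}.
\]
The function $\beta$ is smooth and convex, $\beta(1)=0$, and $\beta(0)$ is the similarity dimension. Put $\alpha_q=-\beta'(q)$ and $\beta^*(\alpha)=\inf_{q\in\R}(q\alpha+\beta(q))$, so that $\beta^*(\alpha_q)=q\alpha_q+\beta(q)$. In the levelwise equicontractive case $\beta(q)=\chi^{-1}\sum_j\theta_j\log\sum_kp_{j,k}^q$, and as $q\to\infty$ the exponents $\alpha_q$ decrease to
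\[
\underline\alpha=-\chi^{-1}\sum_j\theta_j\log\max_kp_{j,k}.
\]

\begin{theorem}\label{thm:mf}
Suppose that a levelwise equicontractive RIFS on $\R$ has no exact overlaps and that $\beta(0)\le1$. Then the following hold for $\Prob$-a.a.\ $\omega$.
\begin{enumerate}
\item The largest number $\Theta_n(\omega)$ of codings in $\Lambda_{\omega,n}$ with a common value of $\xi_n$ satisfies $\log\Theta_n(\omega)=o(n)$.
\item $\tau_\omega(q)=-\beta(q)$ for all $q\ge0$, and $\dimllc\mu_\omega(x)\ge\underline\alpha$ for all $x\in K_\omega$.
\item For every $\alpha\in[\underline\alpha,\alpha_0]$, the set $E_{\omega,\alpha}$ is non-empty and
\begin{equation}\label{eq:mf}
\dim_HE_{\omega,\alpha}=\dim_H\underline E_{\omega,\alpha}=\dim_H\overline E_{\omega,\alpha}=\beta^*(\alpha).
\end{equation}
\end{enumerate}
\end{theorem}

Part (1) is a random form of the asymptotically weak separation condition. Its deduction from the $L^q$-spectrum, and the idea of Lemma \ref{lem:level}, follow \cite{BF}.

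The next two lemmas hold for every RIFS on $\R$. Call $\omega$ \emph{generic} if each letter $j$ has frequency $\theta_j$ in $\omega$.

\begin{lemma}\label{lem:smallq}
If $\omega$ is generic, then $\tau_\omega(q)\ge-\beta(q)$ for $0\le q\le1$.
\end{lemma}

\begin{proof}
Stop each coding the first time that $|r_{\omega,\sigma}|\le\delta$. The stopped codings have length $O(\log(1/\delta))$, and each of their cylinders meets $O(1)$ intervals of the $\delta$-grid. Since $x\mapsto x^q$ is subadditive, $\sum_J\mu_\omega(J)^q$ is at most a constant times
\[
\delta^{-\beta(q)}\sum_{\sigma\text{ stopped}}p_{\omega,\sigma}^q|r_{\omega,\sigma}|^{\beta(q)}\le\delta^{-\beta(q)}\sum_{n\le O(\log(1/\delta))}\ \prod_{i\le n}D_{\omega_i}(q)=\delta^{-\beta(q)-o(1)}.\qedhere
\]
\end{proof}

Let $\widetilde\mu_{\omega,q}$ be the random self-similar measure with the weights
\[
\widetilde p_{j,k}=p_{j,k}^q|r_{j,k}|^{\beta(q)}/D_j(q).
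\]
For generic $\omega$, the strong law of large numbers shows that almost every coding $\sigma$ chosen with these weights satisfies
\begin{equation}\label{eq:lln}
\frac{\log p_{\omega,\sigma^n}}{\log|r_{\omega,\sigma^n}|}\to\alpha_q,\qquad
\frac{\log\widetilde p_{\omega,\sigma^n}}{\log|r_{\omega,\sigma^n}|}\to\beta^*(\alpha_q).
\end{equation}

\begin{lemma}\label{lem:level}
Let $\omega$ be generic and $q\ge0$. Suppose that $\tau_\omega(q)\ge-\beta(q)$ and that $\widetilde\mu_{\omega,q}$ vanishes on Borel sets of dimension less than $\beta^*(\alpha_q)$. Then $\widetilde\mu_{\omega,q}(E_{\omega,\alpha_q})=1$, and \eqref{eq:mf} holds for $\alpha=\alpha_q$.
\end{lemma}

\begin{proof}
The upper bounds in \eqref{eq:mf} follow from (D1). Let $\alpha'<\alpha_q$. Then $q'\alpha'+\beta(q')<\beta^*(\alpha_q)$, where we take $q'=q$ if $q>0$, and $q'>0$ small if $q=0$. By (D1) and Lemma \ref{lem:smallq}, the set where $\dimllc\mu_\omega\le\alpha'$ is empty or has dimension less than $\beta^*(\alpha_q)$. It is therefore $\widetilde\mu_{\omega,q}$-null. On the other hand, \eqref{eq:lln} gives $\dimulc\mu_\omega\le\alpha_q$ at $\widetilde\mu_{\omega,q}$-almost every point. So $E_{\omega,\alpha_q}$ has full measure, which gives the lower bounds.
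\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mf}]
Apply Theorem \ref{thm:main} with the uniform weights $1/\card\mathcal I_j$, for which $h_q=\beta(0)\chi\le\chi$. For these weights, almost surely,
\[
\bigl(\Theta_n/\card\Lambda_{\omega,n}\bigr)^q\le\Sigma_n=2^{(1-q)\beta(0)\chi n+o(n)},\qquad\card\Lambda_{\omega,n}=2^{\beta(0)\chi n+o(n)}.
\]
Thus $\limsup_n\frac1n\log\Theta_n\le\beta(0)\chi/q$, and (1) follows on letting $q\to\infty$.

Return to the given weights, and fix a generic $\omega$ satisfying (1) and Theorem \ref{thm:main}. For $q>1$, convexity gives $-\beta(q)\le(q-1)\beta(0)\le q-1$, so $\tau_\omega(q)=-\beta(q)$. With Lemma \ref{lem:smallq}, we have $\tau_\omega\ge-\beta$ on $[0,\infty)$. Letting $q\to\infty$ in (D1) shows that $\dimllc\mu_\omega\ge\underline\alpha$ everywhere.

Let $q\ge0$, $\varepsilon>0$ and $n_0\in\N$. Consider the part of $\widetilde\mu_{\omega,q}$ coming from the codings with $\widetilde p_{\omega,\sigma^n}\le2^{-s_n(\beta^*(\alpha_q)-\varepsilon)}$ for all $n\ge n_0$. For these $n$, it gives each interval of length $2^{-s_n}$ mass at most $O(\Theta_n)2^{-s_n(\beta^*(\alpha_q)-\varepsilon)}$. By (1), it vanishes on sets of dimension less than $\beta^*(\alpha_q)-\varepsilon$. By \eqref{eq:lln}, its total mass tends to $1$ as $n_0\to\infty$. Thus Lemma \ref{lem:level} applies and proves (3) for $\alpha=\alpha_q$. Comparing with (D1) gives $\tau_\omega(q)\le-\beta(q)$, which completes (2).

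Only $\alpha=\underline\alpha$ remains. Let $m_j$ be the number of $k$ for which $p_{j,k}$ is maximal. Then $q\underline\alpha+\beta(q)$ decreases to $\beta^*(\underline\alpha)=\chi^{-1}\sum_j\theta_j\log m_j$, so (D1) gives the upper bound. Every point with a coding that uses only maximal weights lies in $E_{\omega,\underline\alpha}$. The uniform measure on these codings gives the lower bound, by (1) and the mass distribution principle.
\end{proof}

\section{Unequal Contraction Factors}\label{sec:5}

We now consider an arbitrary RIFS on $\R$. Let $\Q_0$ be the Bernoulli measure on $\B^\N$ with weights $\theta_jp_{j,k}$. The functions $-\log m_{\omega,n}(S_{\omega,\sigma^n})$ form a subadditive cocycle, so
\[
h_1=\lim_n-\tfrac1n\log m_{\omega,n}(S_{\omega,\sigma^n})=\lim_n\tfrac1nH(S_{\omega,\sigma^n}\mid\omega^n)
\]
exists $\Q_0$-almost surely. For $m=1$, part (1) of the next theorem is the main result of \cite{KK,OA}.

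\begin{theorem}\label{thm:general}
Consider any RIFS on $\R$.
\begin{enumerate}
\item For a.a.\ $\omega$, we have $\dimlc\mu_\omega(x)=\min\{1,h_1/\chi\}$ for $\mu_\omega$-a.a.\ $x$.
\item Suppose there are no exact overlaps. Then $\dim_HK_\omega=\min\{1,\beta(0)\}$ almost surely. If $0\le q\le1$ and $\beta^*(\alpha_q)\le1$, then \eqref{eq:mf} holds almost surely for $\alpha=\alpha_q$.
\end{enumerate}
\end{theorem}

\begin{proof}
A ball of radius $O(|r_{\omega,\sigma^n}|)$ about the point coded by $\sigma$ has measure at least $m_{\omega,n}(S_{\omega,\sigma^n})$. So the upper local dimension is at most $h_1/\chi$ almost everywhere. As for any measure on $\R$, it is also at most $1$ almost everywhere.

For the lower bound, suppose first that the RIFS is levelwise equicontractive. We argue as in \cite{SS}. At $q=1$ the function $\E\log\Sigma_n(\cdot,q)$ vanishes and has derivative $-H(\xi_n\mid\omega^n)$, computed under $\Q_0$. By \eqref{eq:P}, for every $n$,
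\[
\liminf_{q\downarrow1}\frac{\tau_\omega(q)}{q-1}\ge\frac{H(\xi_n\mid\omega^n)-C_0}{n\chi}.
\]
For $\Q_0$ we have $g=h_1$, so the right side tends to $\min\{1,h_1/\chi\}$ by Theorem \ref{thm:entropy}. Now apply (D2).

In general we disintegrate according to the contraction factors, as in \cite{GSSY,SSS}. Fix $e\in\N$ and form a new RIFS whose letters are the possible values $(w,r)$ of $(\omega^e,r_{\omega,\sigma^e})$, with their $\Q_0$-probabilities. The IFS of the letter $(w,r)$ consists of the maps $S_{w,\sigma}$ with $r_{w,\sigma}=r$, with weights proportional to $p_{w,\sigma}$. This RIFS is levelwise equicontractive and has Lyapunov exponent $e\chi$. For each $w$ there are at most $(e+1)^{\card\B}$ values of $r$, so its entropy satisfies $h_1'\ge eh_1-O(\log(e+1))$.

Under $\Q_0$, successive blocks of length $e$ produce an independent sequence $\omega'$ of new letters, and $\mu_\omega=\E[\mu'_{\omega'}\mid\omega]$, where $\mu'_{\omega'}$ is the new random measure. By the first case and (D3), almost every $\mu'_{\omega'}$ vanishes on all Borel sets of dimension less than $\min\{1,h_1'/(e\chi)\}$. Hence so does almost every $\mu_\omega$. Letting $e\to\infty$ proves (1).

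Suppose there are no exact overlaps. By (1) and \eqref{eq:lln}, the local dimension of $\widetilde\mu_{\omega,q}$ is almost surely $\min\{1,\beta^*(\alpha_q)\}$ almost everywhere. For $q=0$ this gives the lower bound for $\dim_HK_\omega$, and Lemma \ref{lem:smallq} with (D1) gives the upper bound. The last assertion follows from (D3) and Lemmas \ref{lem:smallq} and \ref{lem:level}.
\end{proof}

\begin{remark}
The disintegration does not extend Theorem \ref{thm:main} to all RIFS. The $L^q$ sums of an average of measures may be dominated by exponentially rare sequences $\omega'$, and the proof of \eqref{eq:second} needs the letters to be independent. We leave this extension open, together with the validity of \eqref{eq:mf} for $\alpha>\alpha_0$.
\end{remark}

\section{Examples}\label{sec:6}

\subsection{Biased random Bernoulli convolutions}

Let $\fS_j=\{r_jx,\ r_jx+1-r_j\}$, with $0<r_j<1$ and probabilities $p_j$ and $1-p_j$. In \cite{HHT} this system is examined when all the $r_j$ equal the inverse of one simple Pisot number. Suppose instead that $r_j=c_j\lambda$, where the $c_j>0$ are algebraic and $\lambda$ is any transcendental number.

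For distinct codings $\sigma,\sigma'\in\Lambda_{\omega,n}$, the difference $S_{\omega,\sigma}(0)-S_{\omega,\sigma'}(0)$ is a polynomial in $\lambda$ with algebraic coefficients. If the codings first differ in position $i$, the coefficient of $\lambda^{i-1}$ is non-zero. So there are no exact overlaps, and almost surely
\[
\tau_\omega(q)=\min\Bigl\{q-1,\ \frac{\sum_j\theta_j\log(p_j^q+(1-p_j)^q)}{\sum_j\theta_j\log r_j}\Bigr\}\qquad\text{for all }q>1.
\]
If $\prod_jr_j^{\theta_j}\le1/2$, then Theorem \ref{thm:mf} also applies.

For instance, take $r_1=\lambda\in(1/2,1)$, $r_2=\lambda/4$, $\theta_1=\theta_2=1/2$ and $p_1=p_2=p<1/2$. The first IFS overlaps, and $\lambda$ may be a Liouville number. Nevertheless, almost surely, for every $x\in[0,1/2]$ the points of local dimension
\[
\frac{x\log p+(1-x)\log(1-p)}{\log(\lambda/2)}
\]
form a non-empty set of Hausdorff dimension $H(x,1-x)/\log(2/\lambda)$.

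\subsection{A system with a supercritical member}

Let $t$ be irrational. Let $\fS_1$ and $\fS_2$ consist of the maps $(x+d)/4$ with $d\in\{0,1,t\}$ and $d\in\{0,1,2,3,t\}$, respectively. Each $T_n$ can be written uniquely as $A+Bt$ with $A$ and $B$ rational, and the base $4$ digits of $A$ and $B$ recover the coding. So there are no exact overlaps.

The IFS $\fS_2$ has similarity dimension greater than one, and on its own it produces exponentially many overlapping cylinders. Even so, if $3^{\theta_1}5^{\theta_2}\le4$, then by Theorem \ref{thm:mf} the number of overlapping cylinders of the random system is almost surely subexponential. For every choice of weights, \eqref{eq:mf} then holds almost surely on $[\underline\alpha,\alpha_0]$. If $3^{\theta_1}5^{\theta_2}>4$, the pigeonhole principle shows that $\Theta_n$ grows exponentially, so the hypothesis $\beta(0)\le1$ in part (1) of that theorem is sharp.

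\end{document}
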